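\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb, amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\ZZ}{{\mathbb Z}}

\begin{document}

\title[Compactifications of the affine space]{NONALGEBRAIC COMPACTIFICATIONS OF THE AFFINE SPACE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} For every $n\ge 3$ we construct compact complex manifolds which contain $\C^n$ as a Zariski open subset and are not Moishezon. For $n\ge 4$ we determine all the possible algebraic dimensions of a compactification of $\C^n$.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is {\bf compactifications of $\C^n$}. These are the compact connected complex manifolds $X$ containing a closed analytic subset $D$ for which there is a biholomorphism
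$$X\setminus D\simeq \C^n .$$
The boundary $D$ is then a hypersurface, and its irreducible components form a basis of $H^2(X,\ZZ)$. We write $a(X)$ for the algebraic dimension of $X$, and we call $X$ {\bf nonalgebraic} when $a(X)<n$, that is when $X$ is not Moishezon. A compactification which is bimeromorphic to a K\"ahler manifold has $h^{2,0}=0$, and so it is Moishezon.

The study of these manifolds goes back to Hirzebruch's problem list of 1954 \cite{Hirz}, which asks for the classification of those with $b_2=1$. In dimension two, and with no restriction on $b_2$, Kodaira \cite{Koda} and Morrow \cite{Morr} proved that {\it every compactification of $\C^2$ is rational}. In higher dimension, work has concentrated on the cases in which $b_2$ is small or the boundary is smooth; see \cite{VdVe}, \cite{BrMo} and the survey \cite{PeSc}. Recently Li and Zhou \cite{LiZh} showed that $X=\PP^n$ whenever $D$ is a K\"ahler manifold (see also \cite{LiPe}). Nonprojective compactifications of $\C^3$ are known, but they are Moishezon. To our knowledge, it has remained undecided for every $n\ge 3$ whether a compactification of $\C^n$ must be rational, or at least Moishezon.

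For nontrivial {\it quotients} of $\C^2$ the situation is different. Besides its rational compactifications, the torus $(\C^*)^2$ has Serre's compactification by a ruled surface over an elliptic curve \cite[Ch.~VI]{Hart}, and also compactifications by Hopf surfaces \cite{Ueda}. Inoue \cite{Inou} completed a line bundle of negative degree over an elliptic curve by a cycle of rational curves. The resulting {\bf parabolic Inoue surfaces} have algebraic dimension zero, and so do their generalizations due to Enoki \cite{Enok}. Brunella \cite{Brun} classified the surfaces of algebraic dimension zero which compactify a quotient of ${\mathbb D}\times\C$, and asked for the corresponding result for quotients of $\C^2$. Such questions on surfaces fall under the global spherical shell conjecture, a proof of which has recently been announced \cite{Open}; we shall not use it.

In all these two-dimensional examples the fundamental group is infinite. We show here that, from dimension three on, the affine space itself has nonalgebraic compactifications.

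\begin{theorem}\label{main}
For every $q\in\C$ with $0<|q|<1$ there exists a compactification $X_q$ of $\C^3$ with
$$a(X_q)=1 .$$
More precisely, there is a cubic form $f$ on $\C^3$, defining a smooth curve $E\simeq\C^*/q^{\ZZ}$ in the plane at infinity of $\PP^3$, such that:
\begin{enumerate}
\item[(i)] the inclusion of $\C^3$ in $X_q$ extends to an isomorphism of $\PP^3\setminus E$ with a Zariski open subset of $X_q$;
\item[(ii)] $f$ extends to a holomorphic map $X_q\to\PP^1$, and it generates the field of meromorphic functions of $X_q$;
\item[(iii)] the fibre over $0$ is bimeromorphic to a parabolic Inoue surface.
\end{enumerate}
If $q\ne q'$, then $X_q$ and $X_{q'}$ are not bimeromorphic.
\end{theorem}

The proof rests on a comparison of two scales. The cone $\{f=0\}$ is a negative line bundle over $E$ with its zero section contracted, so it can be completed by Inoue's cycle. At a large distance $R$ from the origin, the complex structure of any other fibre of $f$ differs from that of the cone by a negative power of $R$. Now $R$ grows faster than any power of the inverse of the distance to the cycle. Seen from the cycle, the difference is therefore infinitely flat, and the Newlander--Nirenberg theorem allows us to attach the cycle to all the fibres at once. The homogeneity of $f$ then provides the fibre at infinity.

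The closest earlier work that we know is Looijenga's \cite[Ch.~III]{Looi}, where singular Inoue surfaces are smoothed, by deformation theory, to rational surfaces with an anticanonical cycle. Near its zero fibre, $X_q$ is a smoothing of this kind. The extension of a complex structure by flatness is a device familiar from the classification of singular foliations \cite{MaRa}.

In dimension four or more a second construction is available, and it gives manifolds which are much further from being rational.

\begin{theorem}\label{higher}
Let $n\ge 4$ and $0\le a\le n-2$. There exists a compactification $X$ of $\C^n$ with $a(X)=a$, whose boundary consists of three smooth irreducible hypersurfaces with normal crossings. All the rational curves of $X$ lie in a proper analytic subset; in particular, $X$ is not uniruled.
\end{theorem}

Here $X$ is obtained by blowing up two points, one infinitely near to the other, on a quotient manifold of the kind introduced by Calabi and Eckmann \cite{CaEc} and developed in \cite{LoNi} and \cite{Meer}. Combining the two theorems with Kodaira's, and with a standard fact on algebraic reductions, we obtain the following.

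\begin{corollary}\label{corol}
The space $\C^n$ has a nonalgebraic compactification if and only if $n\ge 3$. For $n\ge 4$, the algebraic dimensions of the compactifications of $\C^n$ are exactly $0,1,\dots,n-2$ and $n$.
\end{corollary}

For $n=3$ the values $1$ and $3$ occur and the value $2$ does not. We do not know whether $\C^3$ has a compactification of algebraic dimension $0$; this is the only pair $(n,a)$ left undecided. Our examples have reducible boundary, and it would also be interesting to know whether $b_2=1$ is possible for a nonalgebraic compactification in large dimension.

\section{Preliminaries}

We begin with the restriction on the algebraic dimension. It is well known (compare \cite[\S 12]{Ueno}), and we recall the argument.

\begin{lemma}\label{gap}
If $X$ is a compactification of $\C^n$, $n\ge 2$, then $a(X)\ne n-1$.
\end{lemma}

\begin{proof}
Suppose that $a(X)=n-1$ and take an algebraic reduction \cite[\S 3]{Ueno}. It consists of a smooth modification $X'\to X$ and a surjective holomorphic map $\psi:X'\to B$, with connected fibres, onto a projective manifold of dimension $n-1$, such that all the meromorphic functions on $X'$ come from $B$. Let $D'\subset X'$ be the preimage of the boundary. A general fibre of $\psi$ projects to a compact curve in $X$, which cannot lie in $\C^n$. So $D'$ has positive degree on this fibre, and for large $k$ the coherent sheaf $\psi_*{\mathcal O}(kD')$ has rank at least $2$. After twisting by a sufficiently ample line bundle, it has two generically independent sections. Their quotient is a meromorphic function on $X'$ which does not come from $B$, a contradiction.
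\end{proof}

We now fix $q$, with $0<|q|<1$, and describe Inoue's completion of the cubic cone. Set $E=\C^*/q^{\ZZ}$ and
$$g(z,w)=(qz,z^{-3}w).$$
The quotient $L=(\C^*\times\C)/\langle g\rangle$ is a line bundle of degree $3$ over $E$. Its sections are the holomorphic functions on $\C^*$ satisfying $\theta(qz)=z^{-3}\theta(z)$. A basis $\theta_1,\theta_2,\theta_3$ of sections embeds $E$ in $\PP^2$ as a smooth cubic curve. Let $f$ be its equation, and put
$$K=\{f=0\}\subset\C^3,\qquad K^*=K\setminus\{0\}.$$
Thus $K^*$ is the complement of the zero section in $L^{-1}$, and the map
$$\pi:\C^*\times\C^*\to K^*,\qquad \pi(z,w)=\frac1w\big(\theta_1(z),\theta_2(z),\theta_3(z)\big)$$
is a covering with group $\langle g\rangle$. Note that $\pi(z,\lambda^{-1}w)=\lambda\pi(z,w)$.

Let $\Theta\supset\C^*\times\C^*$ be the smooth toric surface covered by the charts $U_j\simeq\C^2$, $j\in\ZZ$, with coordinates
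$$a_j=z^{j+1}w,\qquad b_j=z^{-j}w^{-1}.$$
In these charts
\begin{equation}\label{chart}
z=a_jb_j,\qquad w=a_j^{-j}b_j^{-j-1}.
\end{equation}
The complement of the torus in $\Theta$ is the divisor $\{z=0\}$, an infinite chain of rational curves. The map $g$ extends to an automorphism of $\Theta$, which sends $U_j$ to $U_{j+3}$.

We shall use the following classical facts \cite{Inou} (see also \cite[\S 4]{Naka} and, for the toric description, \cite{Oda}). The group $\langle g\rangle$ acts freely and properly discontinuously on $\Theta$, and
$$I^*=\Theta/\langle g\rangle=K^*\cup Z,$$
where $Z$ is a cycle of three smooth rational curves. Adding to $I^*$ the zero section of $L^{-1}$, we get a {\it compact} smooth surface $I=I_q$, the parabolic Inoue surface. It is minimal, it satisfies
$$b_1(I)=1\qquad{\rm and}\qquad a(I)=0,$$
and its only irreducible curves are the zero section and the components of $Z$. By compactness of $I$, a sequence in $K^*$ goes to infinity in $\C^3$ if and only if all its limit points in $I$ belong to $Z$.

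Next we compare a conical neighbourhood of $K^*$ with the product $K^*\times\C$. The group $\C^*$ acts on $\C^3$ by homotheties, and on $K^*\times\C$ by
$$\lambda\cdot(p,t)=(\lambda p,\lambda^3t).$$

\begin{lemma}\label{tube}
There exist $\varepsilon>0$, a $\C^*$-invariant open neighbourhood $W$ of $K^*$ in $\C^3\setminus\{0\}$, and a $\C^*$-equivariant smooth retraction $\rho:W\to K^*$ such that
$$\Psi=(\rho,f):W\longrightarrow\Omega=\{(p,t)\in K^*\times\C\ :\ |t|<\varepsilon|p|^3\}$$
is a diffeomorphism, and $|\rho(x)|\le|x|\le2|\rho(x)|$ on $W$.
\end{lemma}

\begin{proof}
Choose a smooth retraction $r$ of a neighbourhood of $E$ in $\PP^2$ onto $E$. When $[x]$ is close to $E$, let $\rho(x)$ be the orthogonal projection of $x$ on the line $r([x])\subset K$. This is an equivariant retraction, and it satisfies the required inequalities.

Along $K^*$, the kernel of $df$ is the tangent space of $K^*$, on which $d\rho$ is the identity. Hence $d\Psi$ is invertible there. Passing to the quotients by $\C^*$, we get a map from a neighbourhood of $E$ in $\PP^2$ to the line bundle $(K^*\times\C)/\C^*$ over $E$. It is the identity on $E$ and a local diffeomorphism along $E$. As $E$ is compact, it restricts to a diffeomorphism from some neighbourhood of $E$ onto the disc bundle $\Omega/\C^*$, for $\varepsilon$ small. We take for $W$ the preimage of this neighbourhood. Then $\Psi$ is a morphism of principal $\C^*$-bundles covering a diffeomorphism, so it is a diffeomorphism.
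\end{proof}

By homogeneity, there is a constant $c>0$ such that
\begin{equation}\label{outside}
|f(x)|\ge c|x|^3\qquad{\rm for}\ x\in\C^3\setminus W.
\end{equation}

\section{Construction of a complex structure at infinity}

In the threefold $I^*\times\C$ we consider the subsets
$$G=Z\times\C\qquad{\rm and}\qquad\widehat\Omega=\Omega\cup G.$$
The function $1/|p|$ extends continuously to $I^*$, by $0$ on $Z$. Hence $\widehat\Omega$ is an open neighbourhood of $G$. It carries the product complex structure $J_0$. On its dense open subset $\Omega$ we have a second complex structure $J$, the image by $\Psi$ of the standard structure of $W\subset\C^3$. The function $t$ is holomorphic for both.

The next lemma is the main point of the construction.

\begin{lemma}\label{flat}
The tensor $J-J_0$, extended by zero on $G$, is of class $C^\infty$ on $\widehat\Omega$.
\end{lemma}

\begin{proof}
We first write down $J$-holomorphic functions over the fundamental annulus $A=\{|q|\le|\zeta|\le1\}$. Let $\Delta\subset\C^*$ be a small disc centred at a point of $A$. The restriction of $\pi$ to $\Delta\times\C^*$ is injective, and its inverse gives local coordinates $(\zeta,\omega)$ on $K^*$, homogeneous of degrees $0$ and $-1$. They can be seen as local sections of ${\mathcal O}_E$ and ${\mathcal O}_E(-1)$, and such sections extend locally to $\PP^2$. After shrinking $\Delta$, we can therefore extend them to holomorphic functions $\zeta',\omega'$ on a conical open subset of $W$, with the same homogeneities.

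Through $\Psi$, we regard $\zeta'$ and $\omega'$ as functions of $(\zeta,\omega,t)$. The quotients $\zeta'/\zeta$ and $\omega'/\omega$ are $\C^*$-invariant, so they are smooth functions of $\zeta$ and
$$y=t\omega^3 .$$
They are equal to $1$ for $y=0$, because $\rho$ is the identity on $K^*$. Shrinking $\Delta$ again, we find $\delta>0$ such that the three functions
\begin{equation}\label{holo}
\zeta'=\zeta\, e^{\alpha(\zeta,y)},\qquad \omega'=\omega\, e^{\beta(\zeta,y)},\qquad t
\end{equation}
are $J$-holomorphic on $\{\zeta\in\Delta,\ |y|<\delta\}$. Here $\alpha$ and $\beta$ are smooth on a neighbourhood of $\overline\Delta\times\{|y|\le\delta\}$, and they vanish for $y=0$. We cover $A$ by finitely many such discs, with a common $\delta$.

Now fix a chart $U_j$ of $\Theta$, write $(a,b)=(a_j,b_j)$, and fix $R>1$. Since $\Theta\to I^*$ is a local biholomorphism, it is enough to prove the assertion in the polydisc $\{|a|,|b|,|t|<R\}$, near $\{ab=0\}$. Let $m$ be a point of this polydisc at which $z=ab$ is small and nonzero. Choose $k\ge1$ so that $q^{-k}z\in A$, and choose one of our discs containing $q^{-k}z$. These choices are kept fixed in a neighbourhood of $m$. There we have the coordinates $(\zeta,\omega)=g^{-k}(z,w)$, that is
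\begin{equation}\label{iterate}
\zeta=q^{-k}z,\qquad \omega=q^{3k(k-1)/2}\,\zeta^{3k}\,w .
\end{equation}

In what follows $C$ denotes various constants which may depend on $j$, $R$ and an order of differentiation, but not on $m$ or $k$. A quantity will be called {\it negligible} if its value at $m$ is bounded by
$$C^k|q|^{k^2}.$$
At $m$ we have $|q|^{k+1}/R\le|a|,|b|\le R$. By (\ref{chart}) it follows that $|a|^{-1}$, $|b|^{-1}$ and $|w|$ are at most $C^k$. Since $|\zeta|\le1$ at $m$, formula (\ref{iterate}) shows that
$$\omega\ is\ negligible.$$
In particular $|y|<\delta$ when $k$ is large, and the functions (\ref{holo}) are defined near $m$.

We claim that $\alpha$, $\beta$ and all their derivatives with respect to the real coordinates underlying $(a,b,t)$ are negligible. Consider first the commuting operators $\zeta\partial_\zeta$, $\omega\partial_\omega$, $\partial_t$ and their conjugates. On functions of $(\zeta,y)$, the operator $\omega\partial_\omega$ acts as $3y\partial_y$. Thus $\zeta\partial_\zeta$, $\omega\partial_\omega$ and their conjugates preserve the class of smooth functions of $(\zeta,y)$ vanishing for $y=0$. Each function in this class is $O(|y|)$, hence $O(|\omega|^3)$. Each further application of $\partial_t$ or $\partial_{\bar t}$ produces a factor $\omega^3$ or $\bar\omega^3$. So all the derivatives of $\alpha$ and $\beta$ by these operators are $O(|\omega|^3)$, uniformly over our finite family of discs.

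By (\ref{chart}) and (\ref{iterate}), $\zeta$ and $\omega$ are constant multiples of monomials in $a,b$, with exponents $O(k)$. Hence $a\partial_a$ and $b\partial_b$ are linear combinations of $\zeta\partial_\zeta$ and $\omega\partial_\omega$, with constant coefficients of size $O(k)$. Finally, passing from $a\partial_a$, $b\partial_b$ to $\partial_a$, $\partial_b$ introduces only bounded powers of $a^{-1}$ and $b^{-1}$, and similarly for the conjugates. All these factors are at most $C^k$, and the claim is proved.

Conversely, $a$ and $b$ are constant multiples of monomials in $\zeta,\omega$, again with exponents $O(k)$. Substituting $\zeta',\omega'$ for $\zeta,\omega$ in these monomials, we get $J$-holomorphic functions
$$a'=a\,e^{n_1\alpha+n_2\beta},\qquad b'=b\,e^{n_3\alpha+n_4\beta},\qquad n_i=O(k).$$
The map $F=(a',b',t)$, defined near $m$, satisfies $dF\circ J=J_0\circ dF$. By the claim, all the derivatives of $F-{\rm id}$ are negligible. For large $k$ we can thus write
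$$J=(dF)^{-1}\circ J_0\circ dF,$$
and we see that $J-J_0$ and all its derivatives are negligible.

Since $|q|^{k+1}\le|ab|\le|q|^k$, a negligible quantity is $O(|ab|^N)$ for every $N$. Thus every derivative of $J-J_0$ tends to zero faster than any power of the distance to $\{ab=0\}$. The extension by zero is therefore smooth.
\end{proof}

We obtain in this way a smooth almost complex structure on $\widehat\Omega$, still denoted by $J$. Its Nijenhuis tensor vanishes on $\Omega$, hence everywhere. By the Newlander--Nirenberg theorem \cite{NeNi}, $(\widehat\Omega,J)$ is a complex manifold.

Since $J=J_0$ along $G$, the three components of $G$ are smooth submanifolds with $J$-invariant tangent spaces. So $G$ is a complex hypersurface for $J$. Moreover, the embedding
$$I^*\to(\widehat\Omega,J),\qquad p\mapsto(p,0)$$
is holomorphic, because on the dense subset $K^*$ it corresponds, through $\Psi$, to the inclusion of $K^*$ in $\C^3$.

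Let us glue $\C^3$ and $(\widehat\Omega,J)$ by the biholomorphism $\Psi:W\to(\Omega,J)$, and call the result
$$X^\circ=\C^3\cup G .$$
The function $f$ extends holomorphically to $X^\circ$, being equal to $t$ on $\widehat\Omega$. It is a submersion outside the origin of $\C^3$.

\begin{lemma}\label{proper}
The manifold $X^\circ$ is Hausdorff, and $f:X^\circ\to\C$ is proper. The homotheties of $\C^3$ extend to a holomorphic $\C^*$-action on $X^\circ$, with $f(\lambda\cdot x)=\lambda^3f(x)$.
\end{lemma}

\begin{proof}
For the first assertion we must check that the graph of $\Psi$ is closed in $\C^3\times\widehat\Omega$. Suppose that $x_\nu\in W$ converges to $x\in\C^3$ and that $\Psi(x_\nu)$ converges to $m\in\widehat\Omega$. The sequence $\rho(x_\nu)$ is bounded in $\C^3$, so $m\notin G$. Then $m\in\Omega$ and $x=\Psi^{-1}(m)$, as desired.

Take now a sequence $x_\nu$ in $X^\circ$ on which $f$ is bounded. If it has a subsequence contained in $G$, or a bounded subsequence in $\C^3$, then it has a limit point. Otherwise we may assume that $x_\nu\in\C^3$ and $|x_\nu|\to\infty$. By (\ref{outside}), $x_\nu\in W$ for large $\nu$, and by Lemma \ref{tube} we have $|\rho(x_\nu)|\to\infty$. Hence a subsequence of $\Psi(x_\nu)=(\rho(x_\nu),f(x_\nu))$ converges to a point of $G$. This proves that $f$ is proper.

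The action $(z,w)\mapsto(z,\lambda^{-1}w)$ extends to $\Theta$ as $(a_j,b_j)\mapsto(\lambda^{-1}a_j,\lambda b_j)$, and it commutes with $g$. So the action of $\C^*$ on $\Omega$ extends smoothly to $\widehat\Omega$. Since $\Psi$ is equivariant, we get a smooth action $\C^*\times X^\circ\to X^\circ$. It is holomorphic on the dense subset $\C^*\times\C^3$, and therefore everywhere.
\end{proof}

\section{Global structure of the threefold}

It remains to add a fibre over $\infty$. By Lemma \ref{proper},
$$Y=f^{-1}(1)\subset X^\circ$$
is a smooth compact surface. It is the union of the affine cubic surface $Y^\circ=Y\cap\C^3$ and of the curve $Z_Y=Y\cap G$. The group $\mu_3$ of cube roots of unity acts on $Y$, and on $\C\times Y$ by $\eta\cdot(s,x)=(\eta s,\eta\cdot x)$. The map $(s,x)\mapsto s^{-1}\cdot x$ induces an isomorphism
$$(\C^*\times Y)/\mu_3\ \simeq\ f^{-1}(\C^*),$$
under which $f$ becomes $s^{-3}$. We use it to glue $(\C\times Y)/\mu_3$ to $X^\circ$.

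The result is a normal complex space $\overline X$, with a holomorphic map $f:\overline X\to\PP^1$. The two pieces are the preimages of $\C$ and of $\PP^1\setminus\{0\}$, and each of them is Hausdorff and proper over its base. Hence $\overline X$ is Hausdorff and compact. The closure $\overline G$ of $G$ is a hypersurface, since in the second piece it is the image of $\C\times Z_Y$.

The group $\mu_3$ acts freely on $Y^\circ$. On $Z_Y$ it fixes only the three nodes, as one sees in the coordinates $(a_j,b_j)$. So $\overline X$ is smooth except at three points, which lie on $\overline G\cap f^{-1}(\infty)$. We define
$$X=X_q\longrightarrow\overline X$$
to be a resolution of these points by a projective morphism which is an isomorphism elsewhere. The complement of $\C^3$ in $X$ is the preimage of $\overline G\cup f^{-1}(\infty)$. Thus
$$X\ is\ a\ compactification\ of\ \C^3 .$$

The map $(s,x)\mapsto[s:x]$ identifies $(\C\times Y^\circ)/\mu_3$ with the open subset $\{[x_0:x]\ :\ f(x)\ne0\}$ of $\PP^3$, compatibly with the standard inclusion of $\C^3$. Hence $\overline X\setminus\overline G=\PP^3\setminus E$, which is assertion (i) of Theorem \ref{main}. The fibre of $f$ over $0$ is
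$$S=K\cup Z=I^*\cup\{0\}.$$
It is the image of a holomorphic map $I\to X$ which contracts the elliptic curve and is an embedding elsewhere. This is assertion (iii).

\begin{lemma}\label{field}
We have $a(X)=1$, and every meromorphic function on $X$ is a rational function of $f$.
\end{lemma}

\begin{proof}
Every irreducible compact subvariety of a Moishezon manifold is Moishezon \cite[\S 3]{Ueno}. Since $a(S)=a(I)=0$, we get $a(X)\ne3$. Lemma \ref{gap} gives $a(X)\ne2$, and $f$ is not constant, so $a(X)=1$. A meromorphic function on $X$ is thus algebraic over $\C(f)$. It is then constant on a general fibre of $f$, because this fibre is connected, and so it comes from $\PP^1$.
\end{proof}

\begin{lemma}\label{moduli}
If $X_q$ and $X_{q'}$ are bimeromorphic, then $q=q'$.
\end{lemma}

\begin{proof}
By resolution of indeterminacies there is a modification $X'\to X_{q'}$ such that $X'$ is obtained from $X_q$ by successively blowing up points and smooth curves. The threefold $X'$ contains a surface bimeromorphic to $I_{q'}$, namely the strict transform of the zero fibre of $X_{q'}$. The exceptional divisors of $X'\to X_q$ are algebraic, so this surface is the strict transform of a surface $S'\subset X_q$.

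As $a(S')=0$, the surface $S'$ is a component of a fibre of $f$. The Milnor fibre $Y^\circ$ is simply connected \cite{Miln}. Hence the smooth models of $Y$ and of $Y/\mu_3$ have finite fundamental group, whereas $b_1(I_{q'})=1$. The exceptional divisors of $X_q\to\overline X$ are algebraic. The only remaining possibility is $S'=S$.

So $I_q$ and $I_{q'}$ are bimeromorphic. Being minimal and not ruled, they are isomorphic, and an isomorphism must match their cycles of rational curves. Now $Z$ is defined on $\Theta$ by the function $z$, and $z\circ g=qz$. The class of ${\mathcal O}(Z)|_Z$ in ${\rm Pic}^0(Z)\simeq\C^*$ is therefore $q$ or $q^{-1}$, according to the orientation of the cycle. Since $|q|<1$ and $|q'|<1$, we conclude that $q=q'$.
\end{proof}

With these two lemmas, Theorem \ref{main} is proved.

\section{Higher dimensions}

We turn to Theorem \ref{higher}; the notation of this section is independent of the previous ones. Let $n\ge4$. For $v\in\C^n$ put $v'=(v_1,v_2)$ and $v''=(v_3,\dots,v_n)$, and set
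$$V=\{v\in\C^n\ :\ v'\ne0,\ v''\ne0\}.$$
We shall first compactify $V$, and then find $\C^n$ inside a blow-up of $V$.

Choose $\xi_1,\xi_2\in{\mathbb R}_{>0}$ and $\xi_3,\dots,\xi_n\in{\rm i}\,{\mathbb R}_{>0}$. Let $r$ be the dimension of the ${\mathbb Q}$-vector space which they span. It can be given any value between $2$ and $n$. Consider the linear flow
$$\varphi_s(v)=(e^{s\xi_1}v_1,\dots,e^{s\xi_n}v_n),\qquad s\in\C .$$
For $v\in V$, the quantity $\log|\varphi_s(v)'|$ depends only on ${\rm Re}\,s$, and $\log|\varphi_s(v)''|$ only on ${\rm Im}\,s$. Both are monotone functions, whose derivatives are at least $\min|\xi_j|$ in absolute value. Hence there is a unique $\sigma(v)\in\C$ such that $\varphi_{-\sigma(v)}(v)$ lies in $\{|v'|=|v''|=1\}$. The function $\sigma$ is continuous on $V$, and for some constant $c$ it satisfies
\begin{equation}\label{sigma}
\sigma(\varphi_s(v))=\sigma(v)+s,\qquad |\sigma(\mu v)-\sigma(v)|\le c\,\big|\log|\mu|\big|\quad(\mu\in\C^*).
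\end{equation}

Let the group $H=\C\times\C^*$ act linearly on $\C^n\times\C^2$ by
$$(s,\mu)\cdot(v,u_1,u_2)=\big(\mu^{-1}\varphi_s(v),\ \mu(u_1+su_2),\ \mu u_2\big).$$
It preserves the open subset $P=V\times(\C^2\setminus\{0\})$.

\begin{lemma}\label{quotient}
The action of $H$ on $P$ is free, proper and cocompact.
\end{lemma}

\begin{proof}
If $(s,\mu)$ fixes $(v,u)$, then $\mu=1$, because $\mu$ is the only eigenvalue of its action on $\C^2$. Then $s=0$ by (\ref{sigma}).

Write $(\tilde v,\tilde u)=(s,\mu)\cdot(v,u)$. We have
\begin{equation}\label{norm}
(1+|s|)^{-1}|\mu||u|\le|\tilde u|\le(1+|s|)|\mu||u| .
\end{equation}
If $(v,u)$ and $(\tilde v,\tilde u)$ stay in a compact subset of $P$, then (\ref{sigma}) and (\ref{norm}) give
$$|s|\le C+c\,\big|\log|\mu|\big|\qquad{\rm and}\qquad\big|\log|\mu|\big|\le C+\log(1+|s|).$$
So $(s,\mu)$ stays in a compact subset of $H$, and the action is proper.

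Finally, fix $(v,u)\in P$, and for $\mu>0$ take $s=-\sigma(\mu^{-1}v)$. Then $|\tilde v'|=|\tilde v''|=1$, and $|s|\le|\sigma(v)|+c|\log\mu|$. By (\ref{norm}), $|\tilde u|$ tends to $0$ as $\mu\to0$ and to infinity as $\mu\to\infty$, so it takes the value $1$. Every orbit therefore meets a fixed product of three spheres.
\end{proof}

The quotient $M=P/H$ is thus a compact connected complex manifold of dimension $n$, and $P\to M$ is a holomorphic principal $H$-bundle. The invariant hyperplanes $\{u_2=0\}$, $\{v_1=0\}$ and $\{v_3=0\}$ define three smooth connected hypersurfaces $\Sigma$, $D_1$ and $D_3$ in $M$, with normal crossings. Each orbit outside $\{u_2=0\}$ contains exactly one point with $u=(0,1)$, and this gives an isomorphism
$$M\setminus\Sigma\simeq V .$$
Under it, $D_1$ and $D_3$ still have the equations $v_1=0$ and $v_3=0$.

\begin{lemma}\label{dimension}
We have $a(M)=n-r$.
\end{lemma}

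\begin{proof}
The lattice $\Lambda=\{m\in\ZZ^n:\sum m_j\xi_j=0\}$ has rank $n-r$. The monomials $\prod_j(u_2v_j)^{m_j}$, $m\in\Lambda$, are $H$-invariant, whence $a(M)\ge n-r$.

Let $\overline H$ be the Zariski closure of $H$ in ${\rm GL}(n+2,\C)$. It is an abelian algebraic group, and it contains the semisimple and unipotent parts of its elements. So it contains the maps $(v,u_1,u_2)\mapsto(v,u_1+su_2,u_2)$, as well as the Zariski closure of the flow $(v,u)\mapsto(\varphi_s(v),u)$. The latter is the $r$-dimensional torus on which the characters in $\Lambda$ are trivial. Taking into account the factor $\C^*$ of $H$, we see that a general orbit of $\overline H$ has dimension $r+2$.

We claim that every $H$-invariant analytic hypersurface $A\subset\C^{n+2}$ is $\overline H$-invariant. Let ${\mathcal I}$ be its ideal in the local ring $({\mathcal O}_0,{\mathfrak m})$ of the origin. The linear group acts algebraically on ${\mathcal O}_0/{\mathfrak m}^k$, so ${\mathcal I}+{\mathfrak m}^k$ is $\overline H$-invariant for every $k$. By Krull's theorem, ${\mathcal I}$ is $\overline H$-invariant too. Hence, for $\gamma\in\overline H$, the two $H$-invariant sets $A$ and $\gamma(A)$ coincide near the origin. But $H$ contains a contraction: for $\mu=1/2$ and $s=N(-1+{\rm i})$, with $N$ large, all the eigenvalues have modulus less than $1$. It follows that $A=\gamma(A)$, as claimed.

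Take now a nonconstant meromorphic function on $M$, and let $h$ be its lift to $P$. The complement of $P$ in $\C^{n+2}$ has codimension $2$, because $n\ge4$. By the Remmert--Stein theorem, the closures of the level hypersurfaces of $h$ are analytic in $\C^{n+2}$, so they are $\overline H$-invariant. At a general point, $dh$ therefore vanishes on the tangent space of the $\overline H$-orbit, which has codimension $n-r$. Thus any $n-r+1$ meromorphic functions on $M$ have linearly dependent differentials. Since $M$ is compact, they are algebraically dependent, by the theorem of Siegel, Thimm and Remmert.
\end{proof}

\begin{lemma}\label{norational}
There are no rational curves on $M$.
\end{lemma}

\begin{proof}
Consider a holomorphic map $\PP^1\to M$. Since $H^1(\PP^1,{\mathcal O})=0$, the structure group of the pull-back of $P\to M$ reduces to the factor $\C^*$ of $H$. The map therefore has local lifts $(v,u)$ to $P$ which differ by transformations $(v,u)\mapsto(\mu^{-1}v,\mu u)$. In other words, there is a line bundle ${\mathcal L}$ on $\PP^1$ such that $u$ is a nowhere vanishing section of ${\mathcal L}^{\oplus2}$, and $v$ a nowhere vanishing section of $({\mathcal L}^{-1})^{\oplus n}$. This forces ${\mathcal L}$ to be trivial. So the map lifts to $P\subset\C^{n+2}$, and it is constant.
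\end{proof}

We can now produce the affine space. Take the point
$$p=(0,1,0,1,0,\dots,0)\in V\subset M,$$
and the affine coordinates on $\C^n$, centred at $p$, given by
$$x=v_1,\qquad y=v_3,\qquad z=(v_2-1,\ v_4-1,\ v_5,\dots,v_n).$$
The property of $V$ which matters here is that
\begin{equation}\label{contains}
\{xy\ne0\}\cup\{p\}\subset V .
\end{equation}

Blow up $\C^n$ at $p$. The complement of the strict transform of $\{x=0\}$ is a chart isomorphic to $\C^n$, with coordinates defined by
$$(x,y,z)=(x_1,\ x_1y_1,\ x_1z_1).$$
In this chart the strict transform of $\{y=0\}$ is $\{y_1=0\}$. Blow up the origin $p_1$ of the chart, and remove the strict transform of $\{y_1=0\}$. What remains of the chart is again a copy $U$ of $\C^n$, with coordinates defined by
$$(x_1,y_1,z_1)=(x_2y_2,\ y_2,\ y_2z_2).$$
Thus $U$ is the complement, in the twice blown up $\C^n$, of the strict transforms of $\{x=0\}$ and $\{y=0\}$. Its projection to $\C^n$ is
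$$(x_2,y_2,z_2)\longmapsto(x_2y_2,\ x_2y_2^2,\ x_2y_2^2z_2),$$
and the image of this map is $\{xy\ne0\}\cup\{p\}$. By (\ref{contains}), the whole of $U$ lies over $V$.

Let then $X\to M$ be the composition of the blow-ups at $p$ and at $p_1$. Denoting strict transforms by a tilde, we have
$$X\setminus\big(\widetilde\Sigma\cup\widetilde D_1\cup\widetilde D_3\big)=U\simeq\C^n .$$
The three boundary components are smooth and have normal crossings. By Lemma \ref{dimension}, $a(X)=a(M)=n-r$, which can be any integer between $0$ and $n-2$. By Lemma \ref{norational}, every rational curve of $X$ lies in the preimage of $p$. This proves Theorem \ref{higher}.

Corollary \ref{corol} follows at once. The only compactification of $\C$ is $\PP^1$, and those of $\C^2$ are rational \cite{Koda}. For $n\ge3$, nonalgebraic ones are given by Theorems \ref{main} and \ref{higher}. When $n\ge4$, Theorem \ref{higher} realizes the algebraic dimensions $0,\dots,n-2$, the projective space realizes $n$, and Lemma \ref{gap} excludes $n-1$.

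\end{document}
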